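\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{question}[mydef]{Question}
\newtheorem{hypothesis}[mydef]{Hypothesis}
\newtheorem{defin}[mydef]{Definition}
\newtheorem{remark}[mydef]{Remark}
\newtheorem{fact}[mydef]{Fact}

\newcommand{\K}{\mathbf{K}}
\newcommand{\Ll}{\mathbb{L}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newcommand{\sq}{\sqsubseteq}
\newcommand{\ot}{\otimes}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}

\title{The first gap in the spectrum of a universal class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of models of a universal class either is eventually constant or grows at least as fast as the number of cardinals. The proof is in ZFC and assumes neither categoricity nor amalgamation. In a countable vocabulary the result reads:

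\begin{thm}\label{abstract-thm}
Let $\psi$ be a universal $\Ll_{\omega_1,\omega}$ sentence. Either $\psi$ has at least $|\alpha|$ models of size $\aleph_\alpha$ for \emph{all} sufficiently large $\alpha$, or $\psi$ has the same number of models in \emph{all} $\lambda \ge \beth_{\omega_1}$.
\end{thm}

\begin{cor}\label{abstract-cor}
If a universal $\Ll_{\omega_1,\omega}$ sentence has finitely many models in arbitrarily large cardinals, then it has one and the same finite number of models in every $\lambda \ge \beth_{\omega_1}$.
\end{cor}

Both statements extend to arbitrary vocabularies, and the bound $|\alpha|$ is optimal. In the constant case we also describe the large models: each is generated, over a small base, by independent copies of a single countably generated extension of that base. The main tool is a new ordering on the class, defined by isomorphism after adding free factors.
\end{abstract}

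\maketitle

\tableofcontents

\section{Introduction}

For a class of structures $K$, let $I(\lambda,K)$ be the number of its members of size $\lambda$, up to isomorphism. For countable first-order theories this function was determined by the work of Morley \cite{morley}, Lachlan \cite{lachlan}, Shelah \cite{shelahfobook}, and Hart, Hrushovski and Laskowski \cite{hhl}. There is a gap at the bottom of the resulting list:

\begin{fact}\label{fo-fact}
Let $T$ be a complete countable first-order theory. Either $I(\lambda,T)$ is eventually constant, or $I(\aleph_\alpha,T) \ge |\alpha|$ for all sufficiently large $\alpha$.
\end{fact}

In his 1986 ICM address \cite{shelah-icm}, Shelah asked for a classification theory of \emph{universal classes}: classes of structures closed under isomorphisms, substructures and unions of chains. Later \cite{sh893} he proposed, as a test question for abstract elementary classes (AECs), to show that $I(\lambda,K)$ is well behaved \emph{without} assuming that it ever takes the value one. The first case of both problems is:

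\begin{question}\label{main-q}
Does Fact \ref{fo-fact} hold for universal classes? In particular, if a universal class has boundedly many models in arbitrarily large cardinals, is the number of its models eventually constant?
\end{question}

We answer this positively. Below, $P^{\ot\lambda}$ is the structure generated by $\lambda$ copies of $P$ that are independent over $M$ (see Section \ref{prod-sec}).

\medskip
\textbf{Main Theorem \ref{main-thm}.}
Let $K$ be a universal class in a vocabulary $\tau$. Exactly one of the following holds.
\begin{enumerate}
\item $I(\aleph_\alpha,K) \ge |\alpha|$ for all sufficiently large $\alpha$.
\item There is $\theta < \beth_{(2^{|\tau|+\aleph_0})^+}$ such that $I(\lambda,K)$ is constant, and at most $2^\theta$, for $\lambda > 2^\theta$. Every model of such a size $\lambda$ has the form $P^{\ot\lambda}$, where the base $M$ has size at most $\theta$ and $P$ is countably generated over $M$.
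\end{enumerate}
\medskip

The earlier results that we know of on the low end of the spectrum concern the value one. Vasey \cite{vasey2} proved Shelah's eventual categoricity conjecture for universal classes, building on Shelah's study of these classes \cite{sh300}, \cite[Chapter V]{shelahaecbook2}. Hyttinen and Kangas \cite{hk} showed that the large models of a categorical universal class are essentially vector spaces or trivial. Eventual categoricity for all AECs was recently obtained in \cite{openai}, which we do not use. These theorems do not apply to a class with two models in every large cardinal. Without categoricity, Shelah \cite{sh893} proved a dichotomy for AECs with arbitrarily large models along a closed unbounded class of cardinals: at its members $\lambda$ of countable cofinality, either there are at least $\lambda$ models or all models have arbitrarily large extensions. The second alternative does not bound the number of models.

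Our strategy is the one of \cite{vasey2}. There, substructure is replaced by an ordering that has amalgamation but may fail the smoothness axiom. Smoothness is then proved by making many copies of a chain that violates it, and a categoricity transfer for tame AECs is applied to the new class. We need a different ordering, since our models need not be saturated for Shelah's. We also need a different source of contradiction, since there is no categoricity cardinal in which every model is an Ehrenfeucht--Mostowski model.

Both come from independent products. If the first alternative of the main theorem fails, two of the models $P^{\ot\lambda} \ot R^{\ot\kappa}$ must be isomorphic as $\kappa$ varies. Hence powers of $P$ \emph{absorb} powers of $R$, after an extension of the base (Section \ref{abs-sec}). Say that $X$ is a \emph{stable factor} of $Y$ if $X$ and $Y$ become isomorphic over $X$ after multiplying by a large power of $P$. The central step, Theorem \ref{ctble-thm}, shows that a model is stably free as soon as most of its countably generated pieces are. It follows that the stable factor ordering is smooth (Section \ref{smooth-sec}). Finally, every large model lies in a tame AEC, ordered by stable factors, which \emph{is} categorical (Section \ref{structure-sec}).

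Several devices are borrowed. The independent product is Shelah's stable amalgamation \cite[V.A, V.B]{shelahaecbook2}; we include a short construction of the form we need. Closing off under an isomorphism goes back to Kaplansky \cite{kaplansky}, the closed sets of Section \ref{sf-sec} are a version of Hill's lemma for filtered modules, and we use Eilenberg's swindle repeatedly. Stable freeness, and the construction along a stationary set in Theorem \ref{smooth-thm}, come from the theory of almost free algebras of Eklof, Mekler and Shelah \cite{em,ms}.

We do not prove the main gap for universal classes: nothing is said here about spectra above $|\alpha|$. Also, the threshold in the first alternative depends only on $|\tau|$ (Corollary \ref{hanf-cor}), but we do not compute it.

The reader should know the definitions of an AEC, Galois types and tameness, as in \cite{baldwinbook}. All other results that we quote are stated in Section \ref{prelim-sec}.

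\section{Preliminaries}\label{prelim-sec}

We write $\|M\|$ for the size of a structure $M$, and $\gen{A}$ for the substructure generated by $A$. The letters $a,b,c$ denote finite tuples, and $\tp(a/C)$ is the complete \emph{quantifier-free} type of $a$ over $C$. We write $X \cong_B Y$ if there is an isomorphism fixing $B$ pointwise. A structure $X \supseteq M$ is \emph{$\nu$-generated over $M$} if $X = \gen{M \cup A}$ for some $A$ with $|A| \le \nu$.

\begin{defin}
A class $K$ of $\tau$-structures is \emph{universal} if it is closed under isomorphisms, substructures and unions of chains.
\end{defin}

Such a class is closed under directed unions, so a structure belongs to it exactly when all its finitely generated substructures do. The models of a universal $\Ll_{\omega_1,\omega}$ sentence form a universal class.

\begin{defin}
$K$ has the \emph{order property of length $\chi$} if there are a quantifier-free first-order formula $\phi$, a model $N \in K$ and tuples $a_i, b_i$ ($i<\chi$) in $N$ such that $N \models \phi(a_i,b_j)$ if and only if $i<j$.
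\end{defin}

\begin{fact}[{\cite[V.B.2.6]{shelahaecbook2}, \cite[\S 2]{grsh}; see \cite[\S\S 6, 7]{vasey2}}]\label{op-fact}
Let $K$ be a universal class. Either $I(\lambda,K) = 2^\lambda$ for all $\lambda > |\tau|+\aleph_0$, or there is $\mu$ with $|\tau|+\aleph_0 \le \mu < \beth_{(2^{|\tau|+\aleph_0})^+}$ such that $K$ does not have the order property of length $\mu^+$. If $K$ is given by a universal $\Ll_{\omega_1,\omega}$ sentence in a countable vocabulary, one can take $\mu < \beth_{\omega_1}$.
\end{fact}

\begin{fact}[Grossberg and VanDieren \cite{gv}]\label{gv-fact}
Let $\K$ be an $\LS(\K)$-tame AEC with amalgamation, joint embedding and arbitrarily large models. If $\K$ is categorical in $\kappa^+$ for some $\kappa > \LS(\K)$, then $\K$ is categorical in all $\lambda \ge \kappa^+$.
\end{fact}

We also use two standard combinatorial facts.

\begin{fact}\label{comb-fact} \
\begin{enumerate}
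\item\label{kueker} (Kueker \cite{kueker}) For every club $\mathcal{C}$ of countable subsets of a set, there are countably many finitary functions on that set, possibly nullary, such that every countable subset closed under them is in $\mathcal{C}$.
\item\label{delta} If $\kappa^{\aleph_0} = \kappa$, then every sequence of $\kappa^+$ countable sets has a subsequence of length $\kappa^+$ forming a $\Delta$-system.
\end{enumerate}
\end{fact}

\section{Independent products}\label{prod-sec}

Until the end of Section \ref{structure-sec} we assume:

\begin{hypothesis}\label{global-hyp}
$K$ is a universal class, $\mu \ge |\tau|+\aleph_0$, and $K$ does not have the order property of length $\mu^+$. All models are in $K$. A set is \emph{small} if it has size at most $\mu$.
\end{hypothesis}

\begin{defin}\label{le-def} \
\begin{enumerate}
\item $M \le N$ if $M \subseteq N$ and, for every $a$ in $N$ and small $C \subseteq M$, the type $\tp(a/C)$ is realized in $M$.
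\item Let $X,Y$ be submodels of a common model, with $M \le X$ and $M \le Y$. Then $X$ is \emph{independent from $Y$ over $M$} if, for every $a$ in $X$ and small $C \subseteq Y$, the type $\tp(a/C)$ is realized in $M$.
\end{enumerate}
\end{defin}

\begin{remark}\label{le-rmk}
The relation $\le$ is transitive. If $M \le N$ and $M \subseteq X \subseteq N$, then $M \le X$. If $M \le X_i$ for all members of a directed system, then $M \le \bigcup_i X_i$. If $M \le N$ and $M \ne N$, then $\|M\| > \mu$. Every $N$ has some $M \le N$ with $\|M\| \le 2^\mu$: take the union of a chain of length $\mu^+$ in which each term realizes all types over small subsets of the earlier terms that $N$ realizes.
\end{remark}

\begin{lem}\label{exist-lem}
Let $M \le X$ and $M \le Y$. There is a model $X \ot_M Y$ generated by copies of $X$ and $Y$ over $M$ such that $X$ is independent from $Y$ over $M$. It is unique up to isomorphism over $X \cup Y$. Independence is symmetric, and is determined by the types of finite tuples from $X \cup Y$.
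\end{lem}
\begin{proof}
For $a$ in $X$, let $D_a$ be the filter on tuples from $M$ generated by the sets $\{a' : \tp(a'/C) = \tp(a/C)\}$, for small $C \subseteq M$. It is proper and $\mu^+$-complete. Define $D_b$ for $b$ in $Y$ in the same way.

\underline{Claim}: For quantifier-free $\phi$, it is impossible that $\{a' : Y \models \phi(a',b)\}$ is $D_a$-positive and $\{b' : X \models \neg\phi(a,b')\}$ is $D_b$-positive.

\underline{Proof of Claim}: Otherwise choose $b_i, a_i$ in $M$ by induction on $i<\mu^+$. Let $b_i$ realize $\tp(b/\{a_j : j<i\})$ and satisfy $\neg\phi(a,b_i)$. Let $a_i$ realize $\tp(a/\{b_j : j \le i\})$ and satisfy $\phi(a_i,b)$. Then $\phi(a_i,b_j)$ holds exactly when $i<j$, against Hypothesis \ref{global-hyp}. $\dagger_{\text{Claim}}$

Replacing $\phi$ by its negation if necessary, suppose $\{b' : \phi(a,b')\}$ is positive. By the claim for $\neg\phi$, we have $\phi(a',b)$ for almost all $a'$. By the claim for $\phi$, we then have $\phi(a,b')$ for almost all $b'$. There are at most $\mu$ formulas, so there is a complete type $p_{a,b}$ with
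\[
\tp(a',b) = p_{a,b} = \tp(a,b') \quad \text{for almost all } a' \text{ and almost all } b'.
\]
These types are compatible with passing to subtuples. They contain the diagrams of $X$ and $Y$, and they identify the two copies of each element of $M$. They therefore describe a structure generated by $X \cup Y$. Its finitely generated substructures embed into $Y$, so it is in $K$. By $\mu^+$-completeness of $D_a$, in this structure $X$ is independent from $Y$.

Conversely, suppose $X$ is independent from $Y$ in some model. Then the set of $a'$ with $\tp(a',b) = \tp(a,b)$ is $D_a$-positive, so $\tp(a,b) = p_{a,b}$. Thus independence is equivalent to having $\tp(a,b) = p_{a,b}$ for all $a,b$. This gives the remaining assertions.
\end{proof}

\begin{lem}\label{calc-lem}
Let $M \le X$, $M \le Y$ and $M \le Z$, and write $\ot$ for $\ot_M$.
\begin{enumerate}
\item\label{calc-1} $X \le X \ot Y$ and $Y \le X \ot Y$.
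\item\label{calc-2} If $M \subseteq X_0 \subseteq X$ and $M \subseteq Y_0 \subseteq Y$, then $\gen{X_0 \cup Y_0} = X_0 \ot Y_0$, and this model meets $X$ in $X_0$.
\item\label{calc-3} Base change: if $M \subseteq B \le X$, then $X \ot Y = X \ot_B (B \ot Y)$.
\item\label{calc-4} $(X \ot Y) \ot Z = X \ot (Y \ot Z)$.
\end{enumerate}
\end{lem}
\begin{proof}
A tuple of $X \ot Y$ has the form $t(a,b)$, with $a$ in $X$, $b$ in $Y$ and $t$ a tuple of terms. Given a small $C \subseteq X$, choose $b'$ in $M$ with the type of $b$ over $Ca$. Then $t(a,b')$ has the type of $t(a,b)$ over $C$, and it lies in any submodel containing $M$ and $a$. This proves (\ref{calc-1}), the last part of (\ref{calc-2}), and the independence required in (\ref{calc-3}). The first part of (\ref{calc-2}) is clear.

For (\ref{calc-4}), work in $(X \ot Y) \ot Z$. By (\ref{calc-2}), $Y$ and $Z$ are independent. Let $b$ be in $Y$, $c$ in $Z$, and let $C \subseteq X$ be small. Replace $c$ by $c'$ in $M$ with the same type over $Cb$. Then replace $bc'$ by a tuple of $M$ with the same type over $C$. This shows that $\gen{Y \cup Z}$ is independent from $X$.
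\end{proof}

We can therefore form the product $\bigotimes_{i \in I} X_i$ over $M$ of any family with $M \le X_i$, as the directed union of the finite products. The empty product is $M$. Factors may be permuted and regrouped, isomorphisms over $M$ may be multiplied, and every subproduct is $\le$ the whole product. We write $X^{\ot I}$ for the product of $I$ copies of $X$, and omit the base when it is clear.

\begin{lem}[Extending the base]\label{extend-lem}
Let $B \le X$, $B' \le X'$, and let $B, B' \le S \le Z$. If $S \ot_B X \cong_S S \ot_{B'} X'$, then for every cardinal $\kappa$,
\[
Z \ot_B X^{\ot\kappa} \cong_Z Z \ot_{B'} (X')^{\ot\kappa}.
\]
\end{lem}
\begin{proof}
By base change, the left side is the product over $S$ of $Z$ and $\kappa$ copies of $S \ot_B X$. Similarly for the right side.
\end{proof}

\begin{remark}[Closing off]\label{close-rmk}
Let $h$ be an isomorphism between two products, and start with at most $\nu$ factors on each side, where $\nu \ge \mu$ bounds the sizes of all factors. Each element of a product is a term in elements of finitely many factors. Adding alternately the factors needed to express images and preimages, we reach in $\omega$ steps two subproducts, with at most $\nu$ factors each, that correspond under $h$.

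If $h$ is the identity on a common base $M$, only generators over $M$ need attention. It is then enough that $\nu$ be infinite and the factors be $\nu$-generated over $M$. A factor that is not $\nu$-generated can be replaced by a $\nu$-generated submodel of it, by Lemma \ref{calc-lem}.(\ref{calc-2}). We call this procedure \emph{closing off}.
\end{remark}

\section{Absorption}\label{abs-sec}

The following is the dividing line behind the main theorem.

\begin{defin}\label{abs-def}
$K$ has \emph{absorption} if the following holds. Let $M \le P$ and $M \le R$ with $P \ne M$. Let $\nu$ be an infinite cardinal such that $P$ and $R$ are $\nu$-generated over $M$, and put $S := P^{\ot\nu} \ot R^{\ot\nu}$. Then
\[
S \ot P^{\ot\nu} \ot R^{\ot\nu} \cong_S S \ot P^{\ot\nu}.
\]
\end{defin}

\begin{remark}\label{abs-rmk}
Absorption has two immediate consequences. Since $R \ot R^{\ot\nu} \cong_M R^{\ot\nu}$, it gives $S \ot R \ot P^{\ot\nu} \cong_S S \ot P^{\ot\nu}$. If also $R \ne M$, we may exchange $P$ and $R$ and obtain $S \ot P^{\ot\nu} \cong_S S \ot R^{\ot\nu}$.
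\end{remark}

\begin{thm}\label{nonstructure-thm}
If $K$ does not have absorption, then $I(\aleph_\alpha,K) \ge |\alpha|$ for all sufficiently large $\alpha$.
\end{thm}
\begin{proof}
Let $M,P,R,\nu$ be a counterexample, and let $\kappa_0 := \|P\|+\|R\|+\nu+\mu$. Fix $\alpha \ge \kappa_0^+$ and put $\lambda := \aleph_\alpha$. There are $|\alpha|$ cardinals $\kappa \in [\kappa_0,\lambda)$. For each of them, $N_\kappa := P^{\ot\lambda} \ot R^{\ot\kappa}$ has size $\lambda$. We show that these models are pairwise nonisomorphic.

Suppose $\kappa<\kappa'$ and $N_\kappa \cong N := N_{\kappa'}$. Then $N$ has a second decomposition $\tilde P^{\ot\lambda} \ot \tilde R^{\ot\kappa}$, over some base $\tilde M$. Closing off, find $A \subseteq A'$ of sizes at most $\kappa$ and $\kappa'$ which are subproducts in both decompositions. Arrange that $A$ contains all factors $\tilde R$, and that $A'$ contains all factors $R$ and $\kappa'$ factors $P$. Counting the remaining factors gives
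\begin{align*}
A \ot_M (P^{\ot\lambda} \ot R^{\ot\kappa'}) &\cong_A A \ot_{\tilde M} \tilde P^{\ot\lambda}, \\
A' \ot_M P^{\ot\lambda} &\cong_{A'} A' \ot_{\tilde M} \tilde P^{\ot\lambda}.
\end{align*}
Extend the base in the first line from $A$ to $A'$ (Lemma \ref{extend-lem}) and compare with the second:
\[
A' \ot P^{\ot\lambda} \ot R^{\ot\kappa'} \cong_{A'} A' \ot P^{\ot\lambda}.
\]
Here $A' = P^{\ot\kappa'} \ot R^{\ot\kappa'}$ and the isomorphism fixes $M$. Close off again, keeping exactly $\nu$ factors from each displayed power and from each of the two powers in $A'$. The result is the isomorphism required in Definition \ref{abs-def}, a contradiction.
\end{proof}

\section{Stable factors}\label{sf-sec}

From now until the end of Section \ref{structure-sec}, we assume that $K$ has absorption. In this section we also assume:

\begin{hypothesis}\label{sf-hyp}
$M$ is a model and $\PP$ is a nonempty set of models $P$ such that $M \le P$, $P \ne M$, and $P$ is countably generated over $M$.
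\end{hypothesis}

An \emph{extension} is a model $X$ with $M \le X$. Products and generation are over $M$ unless another base is named. An extension is \emph{free} if it is a product of copies of members of $\PP$. Note that $\|M\| > \mu$, so a countably generated extension has size $\|M\|$.

\begin{defin}
Let $X \subseteq Y$ be extensions. We say $X$ is a \emph{stable factor} of $Y$, written $X \sq Y$, if $Y \ot F \cong_X X \ot F'$ for some free $F$ and $F'$.
\end{defin}

\begin{remark}\label{size-rmk}
We can take $F = F'$ to consist of $\kappa$ copies of each member of $\PP$, for any large enough $\kappa$. If $\PP = \{P\}$, $\kappa$ is infinite and $Y$ is $\kappa$-generated, then closing off shows that $F = F' = P^{\ot\kappa}$ works.
\end{remark}

\begin{lem}\label{sf-lem}
All models below are extensions.
\begin{enumerate}
\item\label{sf-1} $\sq$ is a partial order, $X \sq X \ot F$ for free $F$, and $X \sq Y$ implies $X \le Y$.
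\item\label{sf-2} Coherence: if $X \subseteq Y$, $X \sq Z$ and $Y \sq Z$, then $X \sq Y$.
\item\label{sf-3} If $B \le X$ and $B \le U \sq Y$, then $X \ot_B U \sq X \ot_B Y$.
\item\label{sf-4} If $M \sq X_i$ for all $i$, then $M \sq \bigotimes_i X_i$.
\item\label{sf-5} If $\gen{X_i : i \le \delta}$ is continuous and $X_i \sq X_{i+1}$ for all $i<\delta$, then $X_0 \sq X_\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $F$ be as in Remark \ref{size-rmk}, with $\kappa$ large. Transitivity follows by composing isomorphisms. If $X \sq Y$, then $X \le X \ot F \cong_X Y \ot F$, so $X \le Y$. For (\ref{sf-2}), we have $Y \ot F \cong_Y Z \ot F \cong_X X \ot F$. For (\ref{sf-3}), base change and associativity give $(X \ot_B Y) \ot F = X \ot_B (Y \ot F)$, and likewise for $U$; now multiply the isomorphism $Y \ot F \cong_U U \ot F$ by the identity of $X$. For (\ref{sf-4}), multiply the isomorphisms $X_i \ot F \cong_M F$.

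For (\ref{sf-5}), build an increasing chain of isomorphisms $h_i : X_i \ot F^{\ot i} \to X_0 \ot F^{\ot i}$ over $X_0$. Take unions at limits. To get $h_{i+1}$, apply $X_{i+1} \ot F \cong_{X_i} X_i \ot F$ using the new copy of $F$, and then apply $h_i$ multiplied by the identity of that copy.
\end{proof}

The next theorem is where absorption does its work. Absorption trivializes a model only after the base has been extended by copies of that same model. The point is that, along a filtration, only copies of \emph{smaller} pieces are needed, and those are harmless by induction.

\begin{thm}\label{ctble-thm}
Let $N$ be an extension. If $M \sq \gen{M \cup A}$ for a club of countable $A \subseteq N$, then $M \sq N$.
\end{thm}
\begin{proof}
Fix functions for this club as in Fact \ref{comb-fact}.(\ref{kueker}). We prove, by induction on $\nu := |A|$, that $M \sq X := \gen{M \cup A}$ for every $A \subseteq N$ closed under these functions. For countable $A$ this is the hypothesis, so let $\nu$ be uncountable. Fix $P \in \PP$ and let $S := X^{\ot\nu} \ot P^{\ot\nu}$. By Remark \ref{abs-rmk} there is an isomorphism over $S$
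\[
h : S \ot X \ot P^{\ot\nu} \to S \ot P^{\ot\nu}.
\]
Closing off, choose increasing continuous chains of sets $A_\alpha \subseteq A$ and $I_\alpha \subseteq \nu$, for $\alpha<\nu$, such that:
\begin{enumerate}
\item $|A_\alpha| + |I_\alpha| \le |\alpha|+\aleph_0$, and $\bigcup_\alpha A_\alpha = A$.
\item $A_\alpha$ is closed under the chosen functions.
\item With $X_\alpha := \gen{M \cup A_\alpha}$ and $S_\alpha := X_\alpha^{\ot I_\alpha} \ot P^{\ot I_\alpha} \subseteq S$, the map $h$ sends $S_\alpha \ot X_\alpha \ot P^{\ot I_\alpha}$ onto $S_\alpha \ot P^{\ot I_\alpha}$.
\end{enumerate}
Fix $\alpha$ and let $\beta := \alpha+1$. Since $h$ fixes $S_\beta$, it sends the pair of models
\[
S_\beta \ot X_\alpha \ot P^{\ot I_\alpha} \subseteq S_\beta \ot X_\beta \ot P^{\ot I_\beta}
\]
onto the pair $S_\beta \ot P^{\ot I_\alpha} \sq S_\beta \ot P^{\ot I_\beta}$. So the first inclusion is also a stable factor.

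By the induction hypothesis $M \sq X_\beta$, hence $M \sq S_\beta$ by Lemma \ref{sf-lem}.(\ref{sf-4}). By Lemma \ref{sf-lem}.(\ref{sf-3}) it follows that $X_\gamma \sq S_\beta \ot X_\gamma \ot P^{\ot I_\gamma}$ for $\gamma = \alpha,\beta$. Thus $X_\alpha$ and $X_\beta$ are both stable factors of $S_\beta \ot X_\beta \ot P^{\ot I_\beta}$, and $X_\alpha \sq X_\beta$ by coherence. Lemma \ref{sf-lem}.(\ref{sf-5}) now gives $M \sq X_0 \sq X$.
\end{proof}

A witness to $M \sq N$ gives a large supply of stable factors of $N$.

\begin{defin}
A \emph{presentation} of an extension $N$ is an identification over $M$
\[
N \ot \bigotimes_{i \in I} P_i = \bigotimes_{j \in J} Q_j,
\]
where all $P_i$ and $Q_j$ are copies of members of $\PP$. Write $P^s$ and $Q^u$ for the subproducts indexed by $s \subseteq I$ and $u \subseteq J$. The set $u$ is \emph{closed} if $Q^u = X \ot P^s$ for some $s \subseteq I$ and some $X$ with $M \subseteq X \subseteq N$. In that case $X = Q^u \cap N$ by Lemma \ref{calc-lem}.(\ref{calc-2}), and we write $N^u := X$.
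\end{defin}

\begin{lem}\label{closed-lem}
Fix a presentation of $N$.
\begin{enumerate}
\item\label{cl-1} The empty set is closed and $N^\emptyset = M$. A union of closed sets $u_k$ is closed, and the corresponding model is generated by the $N^{u_k}$.
\item\label{cl-2} Every countable subset of $J$ is contained in a countable closed set. Every countable subset of $N$ is contained in $N^u$ for some countable closed $u$.
\item\label{cl-3} If $u$ is closed, then $N^u \sq N$ and $N^u$ is $(|u|+\aleph_0)$-generated.
\item\label{cl-4} If $v$ and the sets $u_k \supseteq v$ are closed, and the $u_k \setminus v$ are pairwise disjoint, then the $N^{u_k}$ generate their product over $N^v$.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{cl-1}) is clear, and (\ref{cl-2}) is closing off.

For (\ref{cl-3}), we have $N^u \sq Q^u \sq Q^J$ and $N \sq Q^J$, so coherence applies. The generators of $Q^u$ are terms in $P^s$ and in $|u|+\aleph_0$ elements of $N^u$. These elements generate $N^u$ over $M$, by Lemma \ref{calc-lem}.(\ref{calc-2}).

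For (\ref{cl-4}), by (\ref{cl-1}) it suffices to treat two closed sets $u,u'$ with $u \cap u' = v$. By (\ref{cl-3}), $N^v \le N^u$ and $N^v \le N^{u'}$. Let $a$ be in $N^u$ and let $C \subseteq N^{u'}$ be small. Since $Q^u$ and $Q^{u'}$ are independent over $Q^v$, the type $\tp(a/C)$ is realized by some $t(b,c)$ with $b$ in $N^v$ and $c$ in $P^I$. Since $P^I$ is independent from $N$ over $M$, we can replace $c$ by a tuple of $M$ with the same type over $Cb$. This gives a realization in $N^v$.
\end{proof}

\begin{lem}\label{delta-lem}
Fix a presentation of $N$, and let $\kappa = \kappa^{\aleph_0}$ satisfy $2^{\|M\|} \le \kappa < \|N\|$. There are countable closed sets $v$ and $u_k \supseteq v$, for $k<\kappa^+$, such that the $u_k \setminus v$ are pairwise disjoint, and the $N^{u_k}$ are different from $N^v$ and pairwise isomorphic over $N^v$.
\end{lem}
\begin{proof}
Choose distinct $c_k \in N$ and countable closed $u_k$ with $c_k \in N^{u_k}$. By Fact \ref{comb-fact}.(\ref{delta}) we may assume that the $u_k$ form a $\Delta$-system. Let $v$ be a countable closed set containing its root, and replace $u_k$ by $u_k \cup v$. At most $\|M\|$ of the $c_k$ lie in $N^v$. There are at most $2^{\|M\|}$ isomorphism types over $N^v$ of countably generated models, so $\kappa^+$ of the remaining $N^{u_k}$ share one.
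\end{proof}

\section{Smoothness}\label{smooth-sec}

\begin{hypothesis}\label{single-hyp}
Hypothesis \ref{sf-hyp} holds with $\PP = \{P\}$.
\end{hypothesis}

We first remove the continuity assumption from Lemma \ref{sf-lem}.(\ref{sf-5}).

\begin{lem}\label{union-lem}
Let $\delta$ be a limit ordinal and let $\gen{X_i : i<\delta}$ be $\sq$-increasing, not necessarily continuous, with union $X$. Then $X_i \sq X$ for all $i<\delta$.
\end{lem}
\begin{proof}
It is enough to treat $i=0$. We have $X_0 \le X$ by Remark \ref{le-rmk}. We apply Theorem \ref{ctble-thm} with $X_0$ and $\{X_0 \ot P\}$ in place of $M$ and $\PP$. By base change, this does not alter the meaning of ``$X_0 \sq Y$'' for models $Y \ge X_0$.

Let $F := P^{\ot I}$ be large, and for $i<j<\delta$ fix an isomorphism $h_{ij} : X_j \ot F \to X_i \ot F$ over $X_i$. Let $\HH$ be a countable elementary submodel of a large fragment of the universe, containing these data. For $i \in \HH \cap \delta$ let $Y_i := \gen{X_0 \cup (\HH \cap X_i)}$. Then $Y_i \ot P^{\ot(I \cap \HH)}$ is generated by $X_0$ and $\HH \cap (X_i \ot F)$. Hence for $i<j$ in $\HH \cap \delta$, the map $h_{ij}$ sends $Y_j \ot P^{\ot(I \cap \HH)}$ onto $Y_i \ot P^{\ot(I \cap \HH)}$, so $Y_i \sq Y_j$.

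Apply Lemma \ref{sf-lem}.(\ref{sf-5}) along an $\omega$-sequence that starts at $0$ and is cofinal in $\HH \cap \delta$. This gives $X_0 \sq \gen{X_0 \cup (\HH \cap X)}$. The sets $\HH \cap X$ include a club, so Theorem \ref{ctble-thm} applies.
\end{proof}

To prove smoothness, we place a copy of the given chain below every point of a stationary set. By Lemma \ref{union-lem} the resulting model is still stably free, and so one of the copies must be well behaved.

\begin{thm}[Smoothness]\label{smooth-thm}
If $\gen{X_i : i<\sigma}$ is $\sq$-increasing and $X_i \sq Y$ for all $i<\sigma$, then $\bigcup_{i<\sigma} X_i \sq Y$.
\end{thm}
\begin{proof}
We use induction on $\sigma$. We may assume that $\sigma$ is an infinite regular cardinal. By the induction hypothesis and coherence, we may also assume that the chain is continuous. Call its union $X_\sigma$. Fix $\kappa \ge \|Y\|+\sigma$ and let $F := P^{\ot\kappa}$. Write $U \lhd V$ if $U \subseteq V$ and $V \cong_U U \ot F$. By Remark \ref{size-rmk}, if $U \sq V \lhd W$ and $\|V\| \le \kappa$, then $U \lhd W$.

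Replace $X_i$ by $X_i \ot F^{\ot i}$ and $Y$ by $Y \ot F^{\ot\sigma}$. The hypotheses are preserved, and by coherence the conclusion for the new models implies it for the old ones. So we may assume that $X_i \lhd X_{i+1}$ for all $i<\sigma$.

Call an ordinal \emph{ordinary} if its cofinality is not $\sigma$; this includes zero and the successors. We build a continuous $\subseteq$-increasing chain $\gen{Z_\alpha : \alpha<\kappa^+}$ of extensions of size at most $\kappa$, with $Z_0 = X_0$, such that:
\begin{enumerate}
\item\label{z-1} If $\alpha$ is ordinary and $\alpha \le \beta$, then $Z_\alpha \sq Z_\beta$.
\item\label{z-2} If $\alpha$ is ordinary, then $Z_\alpha \lhd Z_{\alpha+1}$.
\item\label{z-3} If $\delta$ is not ordinary, then the pair $(Z_\delta,Z_{\delta+1})$ is isomorphic over $M$ to $(X_\sigma,Y)$.
\end{enumerate}

This is possible. At a limit $\beta$, (\ref{z-1}) follows from Lemma \ref{union-lem} applied to the ordinary indices below $\beta$. The step after an ordinary ordinal is dictated by (\ref{z-2}). Now let $\delta$ have cofinality $\sigma$. Choose an increasing continuous sequence $\gen{\alpha_i : i<\sigma}$ cofinal in $\delta$, with $\alpha_0 = 0$ and each $\alpha_{i+1}$ the successor of a successor. Every $\alpha_i$ is ordinary, and $Z_{\alpha_i} \lhd Z_{\alpha_{i+1}}$ by (\ref{z-1}) and (\ref{z-2}). The chains $\gen{X_i}$ and $\gen{Z_{\alpha_i}}$ are continuous, start at $X_0$, and are multiplied by $F$ at each step. Hence there is an isomorphism $X_\sigma \to Z_\delta$ over $X_0$ sending each $X_i$ onto $Z_{\alpha_i}$. Extend it to an isomorphism from $Y$ onto a model $Z_{\delta+1}$. Then $Z_{\alpha_i} \sq Z_{\delta+1}$ for all $i$, so (\ref{z-1}) is preserved.

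This is enough. Let $Z$ be the union. By Lemma \ref{union-lem}, $Z_\alpha \sq Z$ for all ordinary $\alpha$. In particular there is an isomorphism $Z \ot P^{\ot\kappa^+} \to Z_0 \ot P^{\ot\kappa^+}$ over $Z_0$. For a club of $\delta<\kappa^+$ it sends $Z_\delta \ot P^{\ot\delta}$ onto $Z_0 \ot P^{\ot\delta}$, and for such $\delta$ coherence gives $Z_\delta \sq Z$. Pick one of cofinality $\sigma$. Since $Z_{\delta+1} \sq Z$, coherence gives $Z_\delta \sq Z_{\delta+1}$. By (\ref{z-3}), $X_\sigma \sq Y$.
\end{proof}

\begin{defin}
Let $\K_P$ be the class of extensions $X$, with constants for the elements of $M$, that have a stable factor isomorphic over $M$ to $P^{\ot\omega_1}$. We order $\K_P$ by $\sq$.
\end{defin}

\begin{remark}\label{pres-rmk}
Suppose $E = \bigotimes_{k<\nu} Q_k \sq N$, where each $Q_k$ is a copy of $P$. An isomorphism $N \ot F \cong_E E \ot F'$ is a presentation of $N$ with $\nu \subseteq J$. In it each $\{k\}$, for $k<\nu$, is closed and $N^{\{k\}} = Q_k$. In particular $M \sq N$.
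\end{remark}

\begin{thm}\label{aec-thm}
$\K_P$ is an AEC with $\LS(\K_P) = \|M\|$. It has amalgamation, joint embedding and arbitrarily large models, and it is $\|M\|$-tame.
\end{thm}
\begin{proof}
The class is closed under $\sq$-extensions. Coherence and the chain axioms are Lemma \ref{sf-lem}.(\ref{sf-2}), Lemma \ref{union-lem} and Theorem \ref{smooth-thm}. For the L\"owenheim--Skolem--Tarski axiom, take the presentation of Remark \ref{pres-rmk} and use closed sets containing $\omega_1$; recall that $\|M\| \ge \mu^+$. By Lemma \ref{sf-lem}.(\ref{sf-3}), $X_1 \ot_{X_0} X_2$ amalgamates $X_1$ and $X_2$ over $X_0$, and $X_1 \ot X_2$ jointly embeds them. The powers of $P$ give arbitrarily large models.

For tameness, let $p,q$ be Galois types over $X \in \K_P$ that agree over all $X_0 \sq X$ in $\K_P$ of size $\|M\|$. Every $\sq$-extension of $X$ has a further one isomorphic over $X$ to $X \ot F$, for any large free $F$. So $p$ and $q$ are the types of some $c,d \in X \ot F$. Choose $X_0$ as above with $c,d \in U := X_0 \ot F$, and note that $U \sq X \ot F$. By assumption there are $Y \sqsupseteq U$ and a $\K_P$-embedding $g : U \to Y$ over $X_0$ with $g(c) = d$. Multiply by $X$ over $X_0$. Since $X \ot_{X_0} U = X \ot F$, Lemma \ref{sf-lem}.(\ref{sf-3}) shows that the inclusion and $g$ induce $\K_P$-embeddings of $X \ot F$ into $X \ot_{X_0} Y$ over $X$. They witness $p=q$.
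\end{proof}

\section{The structure of large models}\label{structure-sec}

We now pass from stable freeness to freeness. Through Theorem \ref{categ-thm} we keep Hypothesis \ref{single-hyp}. To cancel the extra factors, we need the model to contain copies of $P$ of its own.

\begin{defin}
An extension $N$ is \emph{ample} if for every countably generated extension $W \le N$ there is $S \le N$ containing $W$ with $S \cong_W W \ot P^{\ot\omega}$.
\end{defin}

\begin{lem}\label{ample-lem}
Suppose $N$ has a presentation over some base $M_0 \subseteq M$, with respect to some family as in Hypothesis \ref{sf-hyp}. Suppose there are closed sets $w$ and $w_k \supseteq w$, for $k<\omega_1$, such that $N^w = M$, each $N^{w_k} \cong_M P$, and the $w_k \setminus w$ are pairwise disjoint. Then $N$ is ample. In particular, every member of $\K_P$ is ample.
\end{lem}
\begin{proof}
Given $W$, choose a countable closed $u$ with $W \subseteq W' := N^{w \cup u}$. Choose $\omega$ many $k$ such that $w_k \setminus w$ misses $u$. By Lemma \ref{closed-lem}, $W'$ and these $N^{w_k}$ generate a model $W' \ot P^{\ot\omega} \le N$. Since $W \le W'$, base change and Lemma \ref{calc-lem}.(\ref{calc-1}) give $W \ot P^{\ot\omega} \le W' \ot P^{\ot\omega}$. The last assertion follows from Remark \ref{pres-rmk}, with $w = \emptyset$.
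\end{proof}

\begin{lem}\label{big-factor-lem}
Let $\kappa := 2^{\|M\|}$. If $M \sq N$, $N$ is ample and $\|N\| > \kappa$, then $N$ has a stable factor isomorphic over $M$ to $P^{\ot\kappa^+}$.
\end{lem}
\begin{proof}
Fix a presentation of $N$ with respect to $\{P\}$, and take $v$ and $u_k$ from Lemma \ref{delta-lem}. Let $B := N^v$, and let $X$ be the common isomorphism type of the $N^{u_k}$ over $B$. Powers of $X$ are taken over $B$. The models $N^{u_k}$ for $k<\omega$ generate $W := X^{\ot\omega} \le N$. By ampleness there is $S \le N$ with
\[
S = W \ot P^{\ot\omega} = X^{\ot\omega} \ot_B (B \ot P)^{\ot\omega},
\]
where the last power is over $B$. Apply Remark \ref{abs-rmk} over the base $B$ to $X$ and $B \ot P$. It gives $S \ot_B X^{\ot\omega} \cong_S S \ot P^{\ot\omega}$.

Choose a countable closed $u \supseteq v$ with $S \subseteq Z := N^u$. Then $S \le Z$. All but countably many $k$ satisfy $u_k \cap u = v$. Let $u'$ be the union of $u$ and these $u_k$. By Lemmas \ref{closed-lem}.(\ref{cl-4}) and \ref{extend-lem},
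\[
N^{u'} = Z \ot_B X^{\ot\kappa^+} \cong_Z Z \ot P^{\ot\kappa^+}.
\]
Since $M \sq Z$ by coherence, the right side is isomorphic over $M$ to $P^{\ot\kappa^+}$. Finally, $N^{u'} \sq N$.
\end{proof}

\begin{lem}[Cancellation]\label{cancel-lem}
Let $N$ be an extension of size $\nu > \|M\|$. If $N$ has a stable factor isomorphic over $M$ to $P^{\ot\nu}$, then $N \cong_M P^{\ot\nu}$.
\end{lem}
\begin{proof}
Use the presentation of Remark \ref{pres-rmk}, and list $N$ as $\gen{c_\alpha : \alpha<\nu}$. We build a continuous chain of closed sets $u_\alpha$, with $u_0 = \emptyset$ and $|u_\alpha| \le |\alpha|+\aleph_0$. Given $u_\alpha$, let $\rho := |\alpha|+\aleph_0$. Choose a closed $u' \supseteq u_\alpha$ of size at most $\rho$ with $c_\alpha \in N^{u'}$. Obtain $u_{\alpha+1}$ by adding to $u'$ a set of $\rho$ indices from $\nu \setminus u'$. Then
\[
N^{u_{\alpha+1}} = N^{u'} \ot P^{\ot\rho} \cong_{N^{u_\alpha}} N^{u_\alpha} \ot P^{\ot\rho}.
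\]
The equality is Lemma \ref{closed-lem}.(\ref{cl-4}). The isomorphism comes from Remark \ref{size-rmk}, because $N^{u_\alpha} \sq N^{u'}$. So $N$ is the union of a continuous chain that starts at $M$ and is multiplied by a power of $P$ at each step. The total number of factors is $\nu$.
\end{proof}

\begin{thm}\label{categ-thm}
If $M \sq N$, $N$ is ample and $\lambda := \|N\| > 2^{\|M\|}$, then $N \cong_M P^{\ot\lambda}$.
\end{thm}
\begin{proof}
Let $\kappa := 2^{\|M\|}$. By Lemmas \ref{ample-lem}, \ref{big-factor-lem} and \ref{cancel-lem}, $\K_P$ is categorical in $\kappa^+$. By Theorem \ref{aec-thm} and Fact \ref{gv-fact}, it is categorical in $\lambda$. The model $N$ belongs to $\K_P$ by Lemma \ref{big-factor-lem}, and so does $P^{\ot\lambda}$.
\end{proof}

We drop Hypothesis \ref{single-hyp}. It remains to find suitable $M$ and $P$ for an arbitrary large model. We use Theorem \ref{ctble-thm} twice: first with \emph{all} countably generated extensions as free factors, and then with just one. Put
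\[
\theta := 2^{2^\mu}.
\]

\begin{lem}\label{root-lem}
Let $\|N\| > \theta$. There are $M \le N$ with $\|M\| \le \theta$, and $P$ as in Hypothesis \ref{single-hyp}, such that with respect to $M$ and $\{P\}$ we have that $M \sq N$ and $N$ is ample.
\end{lem}
\begin{proof}
Choose $M_0 \le N$ of size at most $2^\mu$. Let $\PP_0$ contain a representative, over $M_0$, of every proper countably generated $\le$-extension of $M_0$. For $M_0$ and $\PP_0$ the hypothesis of Theorem \ref{ctble-thm} is trivially satisfied, so $N$ has a presentation over $M_0$. All closed sets in this proof refer to it.

Apply Lemma \ref{delta-lem} with $\kappa = \theta$ to get $v^*$ and $\gen{u^*_k : k<\theta^+}$. Next choose a set $w \supseteq v^*$ of size at most $\theta$, which is a union of countable closed sets and satisfies:

\begin{itemize}
\item[$(*)$] Let $v,u$ be countable closed sets with $u \cap w = v$, and let $s \subseteq w$ be countable. Then there is a countable closed $u'$ with $v \subseteq u' \subseteq w$, $u' \cap s \subseteq v$ and $N^{u'} \cong_{N^v} N^u$.
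\end{itemize}

To get $w$, take the union of a chain of length $\omega_1$. At each stage consider all countable $v,s$ inside the current set, with $v$ closed, and all isomorphism types over $N^v$. If some countable closed $u' \supseteq v$ with $u' \cap s \subseteq v$ yields that type, add one such $u'$. There are at most $\theta^{\aleph_0} \cdot 2^{2^\mu} = \theta$ tasks per stage. In the situation of $(*)$, the set $u$ shows that the corresponding task was carried out.

Let $M := N^w$. All but $\theta$ many $k$ satisfy $u^*_k \cap w = v^*$. For these $k$, the models $N^{w \cup u^*_k} = M \ot_{N^{v^*}} N^{u^*_k}$ are proper extensions of $M$ and are isomorphic over $M$. Let $P = N^{w \cup u^*}$ be one of them. By Lemma \ref{ample-lem}, $N$ is ample.

\underline{Claim}: If $u$ is countable and closed, and $R := N^{w \cup u} \ne M$, then $R^{\ot\omega} \cong_M P^{\ot\omega}$.

\underline{Proof of Claim}: Choose a countable closed $v \subseteq w$ containing $(u \cup u^*) \cap w$. Adding $v$ to $u$ and to $u^*$, we may assume that $u \cap w = u^* \cap w = v$. Put $B := N^v$, $Y := N^u$ and $Y^* := N^{u^*}$. Then $R = M \ot_B Y$ and $P = M \ot_B Y^*$, so $Y$ and $Y^*$ differ from $B$. Using $(*)$ repeatedly, find countably many closed subsets of $w$, pairwise disjoint outside $v$, which give $\omega$ copies of $Y$ and $\omega$ copies of $Y^*$ over $B$. By Lemma \ref{closed-lem} they generate $S := Y^{\ot\omega} \ot_B (Y^*)^{\ot\omega}$, and $S \le M$. By Remark \ref{abs-rmk},
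\[
S \ot_B Y^{\ot\omega} \cong_S S \ot_B (Y^*)^{\ot\omega}.
\]
Extend the base from $S$ to $M$. $\dagger_{\text{Claim}}$

For $R$ as in the claim we get $R \ot P^{\ot\omega} \cong_M R \ot R^{\ot\omega} \cong_M P^{\ot\omega}$. So $M \sq R$ with respect to $\{P\}$, and this is trivial if $R = M$. By Lemma \ref{closed-lem}, the countable $A \subseteq N$ such that $\gen{M_0 \cup A} = N^u$ for some countable closed $u$ form a club. For such $A$ we have $\gen{M \cup A} = N^{w \cup u}$. Theorem \ref{ctble-thm}, applied to $M$ and $\{P\}$, gives $M \sq N$.
\end{proof}

Combining Lemma \ref{root-lem} and Theorem \ref{categ-thm}, we obtain:

\begin{thm}\label{structure-thm}
Assume that $K$ has absorption. Every model of size $\lambda > 2^\theta$ is isomorphic to a product $P^{\ot\lambda}$ over some $M$, where $M \le P$, $P \ne M$, $\|M\| \le \theta$, and $P$ is countably generated over $M$.
\end{thm}

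\section{The spectrum of a universal class}

We drop all standing hypotheses and prove the main theorem.

\begin{thm}\label{main-thm}
Let $K$ be a universal class in a vocabulary $\tau$. Exactly one of the following holds.
\begin{enumerate}
\item\label{main-1} $I(\aleph_\alpha,K) \ge |\alpha|$ for all sufficiently large $\alpha$.
\item\label{main-2} There is $\theta < \beth_{(2^{|\tau|+\aleph_0})^+}$ such that $I(\lambda,K)$ is constant, and at most $2^\theta$, for $\lambda > 2^\theta$. Every model of such a size $\lambda$ has the form $P^{\ot\lambda}$, where the base $M$ has size at most $\theta$ and $P$ is countably generated over $M$.
\end{enumerate}
\end{thm}
\begin{proof}
The alternatives exclude each other. Suppose (\ref{main-1}) fails. By Fact \ref{op-fact}, Hypothesis \ref{global-hyp} holds for some $\mu < \beth_{(2^{|\tau|+\aleph_0})^+}$. By Theorem \ref{nonstructure-thm}, $K$ has absorption. Let $\theta := 2^{2^\mu}$. Theorem \ref{structure-thm} gives the description of the models.

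There are at most $2^\theta$ isomorphism types of pairs $(M,P)$ as in that theorem, and each yields a model $P^{\ot\lambda}$ of size $\lambda$ for every $\lambda > \theta$. It remains to see that whether two pairs $(M,P)$ and $(\tilde M,\tilde P)$ yield isomorphic models does not depend on $\lambda$.

Suppose $P^{\ot\lambda} = \tilde P^{\ot\lambda}$ for some $\lambda > \theta$. Closing off, find $A \subseteq A'$ which are subproducts in both decompositions, such that in each decomposition $A$ has $\theta$ factors and $A'$ has $\theta$ further factors. Then $A \ot_M P^{\ot\theta} \cong_A A \ot_{\tilde M} \tilde P^{\ot\theta}$. By Lemma \ref{extend-lem}, for every $\lambda' \ge \theta$,
\[
P^{\ot\lambda'} \cong A \ot_M P^{\ot\lambda'} \cong A \ot_{\tilde M} \tilde P^{\ot\lambda'} \cong \tilde P^{\ot\lambda'}. \qedhere
\]
\end{proof}

As with eventual categoricity, a single large cardinal suffices.

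\begin{cor}\label{hanf-cor}
For every infinite $\chi$ there is an ordinal $\alpha_\chi$ with the following property. If $K$ is a universal class with $|\tau| \le \chi$ and $I(\aleph_\alpha,K) < |\alpha|$ for \emph{some} $\alpha \ge \alpha_\chi$, then $I(\lambda,K)$ has the same value for \emph{all} $\lambda \ge \beth_{(2^\chi)^+}$.
\end{cor}
\begin{proof}
A universal class is determined by its finitely generated members. Up to renaming the vocabulary, there is therefore only a set of such classes. Let $\alpha_\chi$ exceed the thresholds of all those that satisfy Theorem \ref{main-thm}.(\ref{main-1}). Any other class satisfies (\ref{main-2}), and $2^\theta < \beth_{(2^\chi)^+}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract-thm} and Corollary \ref{abstract-cor}]
By Fact \ref{op-fact}, in the proof of Theorem \ref{main-thm} we can take $\mu < \beth_{\omega_1}$. Then $2^\theta < \beth_{\omega_1}$, which gives the theorem. The hypothesis of the corollary rules out the first alternative.
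\end{proof}

\begin{remark}
The bound $|\alpha|$ cannot be improved: the class of all sets with one unary predicate has exactly $|\alpha|$ models of size $\aleph_\alpha$ for every infinite $\alpha$. The constant value can be any finite $n \ge 1$. For example, the class of sets with a unary predicate holding of fewer than $n$ elements has exactly $n$ models in each infinite cardinal.
\end{remark}

\end{document}
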